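\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\epsilon}
\newcommand{\Sig}{\operatorname{Sig}}
\newcommand{\wz}{\operatorname{wz}}
\newcommand{\im}{\operatorname{im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Thin Homotopy and the Signature of Rough Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

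\begin{abstract}
We determine the kernel of Kapranov's surface signature on rough surfaces of arbitrary H\"older exponent. A thin homotopy of rough surfaces is a limit of rank two homotopies in the dyadic rough topology. We prove that two rough surfaces with a common boundary are joined by a thin homotopy if and only if their signatures agree and a secondary $\R/\Z$-valued class of Wess--Zumino type vanishes. It follows that, on the class of all rough surfaces, the signature is a complete invariant of the equivalence relation generated by thin homotopy. This is a two-dimensional form of the uniqueness theorem of Boedihardjo, Geng, Lyons and Yang. Unlike for paths, the answer depends on the regularity. If only exponents above $\theta$ are allowed and the target has dimension at least four, the signature is complete exactly when $\theta<1/2$ or $\theta\ge 2/3$.
\end{abstract}

\maketitle
\tableofcontents

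\section{Introduction}

The signature of a path $x:[0,1]\to V=\R^d$ collects its iterated integrals in the tensor series
\[
\Sig(x)=\sum_{n\ge0}\int_{t_1<\dots<t_n}dx_{t_1}\otimes\dots\otimes dx_{t_n}.
\]
Chen \cite{Chen} showed that, for piecewise regular paths, this series forgets only translation, parametrization and retracings. Hambly and Lyons \cite{HL} extended his theorem to paths of bounded variation. Boedihardjo, Geng, Lyons and Yang \cite{BGLY} then treated all weakly geometric rough paths in the sense of Lyons \cite{Lyons}. The answer is the same at every regularity: the signature of a path is trivial exactly when the path is tree-like.

\medskip
Kapranov \cite{Kap} defined the signature of a surface as the holonomy of a universal $2$-connection. He asked whether it determines the surface up to translation and \emph{thin homotopy}, that is, homotopy of rank at most two \cite{CP}. Bischoff and Lee \cite{BL} proved that it does for piecewise linear surfaces. They identified the signature with the pair formed by the signature of the boundary and the current of the surface. For a closed surface with zero current they matched triangles of opposite orientation, coned off the $1$-skeleton of the image, and applied the Hurewicz theorem. Meanwhile Lee \cite{Lee} and Chevyrev, Diehl, Ebrahimi-Fard and Tapia \cite{CDET} built a theory of \emph{rough surfaces} on Kapranov's construction and extended the signature to them.

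\medskip
In this paper we solve the uniqueness problem for rough surfaces. A geometric rough path is a limit of smooth paths. In the same way, we call a family of rough surfaces a \emph{thin homotopy} if it is a limit, in the rough topology, of Lipschitz homotopies which fix the boundary and have rank at most two (Definition \ref{def:thin}). For $0\le\theta<1$, let $\cR_\theta$ be the class of rough surfaces in $\R^d$ of some H\"older exponent greater than $\theta$. Let $\sim_\theta$ be the equivalence relation generated by thin homotopies of exponent greater than $\theta$. Thus $\cR_0$ is the class of all rough surfaces. Equivalent surfaces always have the same signature. Our main result decides the converse.

\begin{theorem}\label{thm:main}
Let $0\le\theta<1$.
\begin{enumerate}
\item Suppose that $\theta<1/2$, or $\theta\ge2/3$, or $d\le3$. Then two surfaces $\bX,\bY\in\cR_\theta$ with the same boundary satisfy
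\[
\bX\sim_\theta\bY\iff\Sig(\bX)=\Sig(\bY).
\]
Moreover, a surface in $\cR_\theta$ has trivial signature if and only if it is $\sim_\theta$-equivalent to a tree-like surface.
\item Suppose that $1/2\le\theta<2/3$ and $d\ge4$. Then $\cR_\theta$ contains uncountably many pairwise inequivalent surfaces with constant boundary $0$ and trivial signature.
\end{enumerate}
\end{theorem}

The failure in the middle range is caused by a new invariant. Let $K$ be the union of the images of $\bX$ and $\bY$. We define the holonomy around the sphere $\bX-\bY$ of any $U(1)$-gerbe with connection on a neighbourhood of $K$. When the signatures agree, this holonomy depends only on the characteristic class of the gerbe. It then defines a homomorphism on \v Cech cohomology,
\[
\wz(\bX,\bY):\check H^3(K;\Z)\longrightarrow\R/\Z,
\]
which we call the \emph{Wess--Zumino class}. It vanishes for Lipschitz surfaces, because their currents are integral. A rough surface, however, can wind half a time around a $3$-sphere while having zero current. This turns out to be the only thing that the signature misses.

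\begin{theorem}\label{thm:conditions}
Let $\bX,\bY$ be rough surfaces of exponent $\alpha$ with the same boundary, and let $0<\beta<\alpha$. The following are equivalent.
\begin{enumerate}
\item[\textbf{(R)}] \textbf{Rank Condition.} There is a thin homotopy of exponent $\beta$ from $\bX$ to $\bY$.
\item[\textbf{(A)}] \textbf{Approximation Condition.} There are Lipschitz surfaces $X^m\to\bX$ and $Y^m\to\bY$, converging in exponent $\beta$, such that $X^m$ and $Y^m$ have the same boundary and signature.
\item[\textbf{(H)}] \textbf{Holonomy Condition.} We have $\chi(\bX,\bY)=0$ for every differential character $\chi$ on a neighbourhood of $K$.
\item[\textbf{(S)}] \textbf{Signature Condition.} We have $\Sig(\bX)=\Sig(\bY)$ and $\wz(\bX,\bY)=0$.
\end{enumerate}
The homotopy in \textbf{(R)} can be chosen with image in the union of $K$ and countably many triangles.
\end{theorem}

The difficult implication is \textbf{(H)}$\Rightarrow$\textbf{(R)}. The currents of a rough surface are only distributions, so there are no sheets to match. Its image may also have any dimension. The proof rests on two ideas.
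\begin{itemize}
\item[a)] In Section \ref{sec:matching}, we build polyhedral models of the surfaces at all scales. Consecutive models differ by small polyhedral cycles with negligible moments, and these cancel exactly in pairs. We first do this with real coefficients. The Wess--Zumino class is the obstruction to passing to integer coefficients, and binary expansions let us do so without losing the pairing.
\item[b)] In Section \ref{sec:homotopy}, we turn the pairing into a homotopy. Two partners are close in $V$ but may be far apart in the domain, and there are infinitely many pairs. We gather the cycles on a tree which follows the grids of the domain. We then sort them, one scale at a time, onto a tree which follows the grids of $V$. There the partners meet.
\end{itemize}

The elementary step in b) is a quantitative form of the coning and Hurewicz argument of \cite{BL}. A related argument for filling Lipschitz spheres appears in \cite{VW}. The trees of small squares descend from Kaufman's singular map \cite{Kau} and the H\"older maps of Wenger and Young \cite{WY}. The exponent $2/3$ is critical there, as it is in Z\"ust's work on integration and on maps which factor through trees \cite{Z1,Z2}. The real models in a) are a moment-preserving variant of polyhedral deformation \cite{FF}, constructed from Whitney forms.

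\medskip
\textbf{H\"older Surfaces.} Above exponent $2/3$, a rough surface is simply a H\"older map. In Theorem \ref{thm:young} we show that two such maps with the same boundary have the same signature exactly when they are joined, relative to the boundary, by a homotopy whose image has zero three-dimensional measure. Equivalently, the sphere which they form factors through a two-dimensional compactum in which it is cohomologically trivial. The latter is the factorization condition proposed in \cite{BL} as the substitute for a tree.

\medskip
\textbf{Scope.} We measure rough surfaces on dyadic edges and squares only. This weakens the hypotheses on $\bX$ and $\bY$. For exponents above $1/2$ it loses nothing, since the dyadic data extend to all rectangles. For exponents at most $1/2$, we control the intermediate surfaces of our homotopies on dyadic cells only. As in the approximation of weakly geometric rough paths by smooth ones, we allow an arbitrarily small loss of exponent. We make no claim about the endpoint $\beta=\alpha$.

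\section{Rough Surfaces and the Surface Signature}

In this section, we define rough surfaces and their thin homotopies. The \emph{weight} of a monomial form $x^a\,dx_{i_1}\wedge\dots\wedge dx_{i_p}$ on $V$ is $|a|+p$. Let $\Omega^p_N$ be the span of the monomial $p$-forms of weight at most $N$. All currents are compactly supported. The \emph{moments} of a current are its values on $\Omega_N^\bullet$.

Let $\G_N$ be the group of path signatures truncated at level $N$. The starting point and the truncated signature of a path determine the integrals along it of all forms in $\Omega^1_N$. We refer to \cite{FV} for the standard facts on rough paths.

\subsection{Rough Surfaces}
A \emph{cell} $\sigma$ is a vertex, edge or square of a dyadic grid on $I^2=[0,1]^2$, and $z_\sigma$ is its lower left corner. Suppose that $\sigma$ has side $\ell$ and that a map $X:I^2\to V$ is given. To \emph{$\alpha$-normalize} an object attached to $\sigma$ is to transport it by the map $x\mapsto\ell^{-\alpha}(x-X(z_\sigma))$.

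\begin{definition}\label{def:rough}
Let $0<\alpha\le1$ and $N\ge\lfloor2/\alpha\rfloor$. A \emph{rough surface} $\bX$ of exponent $\alpha$ consists of a continuous map $X:I^2\to V$, an element $\bx_e\in\G_N$ for each edge $e$, and a linear functional $T_Q$ on $\Omega^2_N$ for each square $Q$, subject to the following conditions.
\begin{enumerate}
\item The first level of $\bx_e$ is the increment of $X$ along $e$. Under subdivision, $\bx_e$ is multiplicative and $T_Q$ is additive.
\item We have $T_Q(d\eta)=T_{\partial Q}(\eta)$ for $\eta\in\Omega^1_N$, where $T_e$ is the functional determined by $X(z_e)$ and $\bx_e$.
\item The supremum $\|\bX\|_\alpha$ of the norms of the $\alpha$-normalized data $\bx_e$, $T_Q$ is finite.
\end{enumerate}
For a vertex $v$, we let $T_v$ be evaluation at $X(v)$. Two rough surfaces have the \emph{same boundary} if their data agree on all cells in $\partial I^2$. A sequence \emph{converges in exponent} $\alpha$ if its norms $\|\cdot\|_\alpha$ are bounded and its data converge on each cell.
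\end{definition}

A Lipschitz map defines a rough surface by integration. If $\alpha>2/3$, we may take $N=2$, and then every $\alpha$-H\"older map has a unique lift, given by Young integration along edges. The next lemma is the form of the extension theorems of \cite{Lee,CDET} that we need.

\begin{lemma}\label{lem:extension}
Let $\bX$ be a rough surface of exponent $\alpha$.
\begin{enumerate}
\item The map $X$ is $\alpha$-H\"older, and along each edge the data define a weakly geometric $\alpha$-H\"older rough path.
\item The $T_\sigma$ extend to currents supported in $X(\sigma)$, which are additive under subdivision and satisfy $\partial T_\sigma=T_{\partial\sigma}$. After $\alpha$-normalization, they are uniformly bounded functionals on the $C^{N+1}$ forms on a fixed ball.
\item The data extend uniquely to every larger $N$.
\end{enumerate}
The bounds depend on $\bX$ only through $\|\bX\|_\alpha$, and the extensions are continuous under convergence in exponent $\alpha$.
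\end{lemma}

\begin{proof}
Part (1) is the usual dyadic chaining argument. On edges, the rest follows from Lyons' extension theorem and rough integration.

Let $Q$ be a square, normalized to have side $1$. For a smooth form $\omega$, let $\omega_{Q'}$ be its Taylor polynomial of weight at most $N$ at $X(z_{Q'})$. Consider the sum $\sum T_{Q'}(\omega_{Q'})$ over the subsquares $Q'$ of side $2^{-n}$. Consecutive sums differ by $O(4^n2^{-n\alpha(N+1)}\|\omega\|_{C^{N+1}})$. Since $\alpha(N+1)>2$, the sums converge, at a rate controlled by $\|\bX\|_\alpha$. The limit $T_Q(\omega)$ has the stated support, additivity, bound and continuity.

An additive function of squares which is $O(\ell^{\alpha(N+1)})$ on squares of side $\ell$ must vanish. This gives uniqueness. It also applies to $T_Q(d\eta)-T_{\partial Q}(\eta)$, where we may replace $\eta$ by $\eta-\eta_Q$. This gives the boundary formula.
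\end{proof}

By \cite[\S1.5]{Kap} and \cite[\S5.4]{BL}, an element of Kapranov's group is determined by its boundary and its abelianization. For a surface, these are the signature of the boundary loop and the integrals of polynomial $2$-forms. We work in these coordinates and write
\[
\Sig(\bX)=\Big(\Sig(\partial\bX),\ \big(T_{I^2}((x-X(0))^a\,dx_i\wedge dx_j)\big)_{a,\,i<j}\Big).
\]
In these coordinates, multiplicativity and the boundary condition of a double group become conditions (1) and (2) of Definition \ref{def:rough}. Hence a group-valued H\"older rough surface in the sense of \cite{Lee,CDET} restricts to a rough surface in our sense. By uniqueness of the extension, its signature is unchanged.

\begin{remark}
Suppose that $\alpha>1/2$. Young integration defines the signature along every horizontal or vertical segment. A rectangle contains $O(1/\ell)$ maximal dyadic squares of side $\ell$, and each has $T_Q=O(\ell^{2\alpha})$. Summing over these squares extends the data to all rectangles.
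\end{remark}

\subsection{Thin Homotopy}

\begin{definition}\label{def:thin}
A family $(\mathbf H_t)_{t\in[0,1]}$ of rough surfaces is a \emph{thin homotopy of exponent} $\beta$ if there are Lipschitz maps $H^m:[0,1]\times I^2\to V$ such that
\begin{itemize}
\item \textbf{(thinness)} $dH^m$ has rank at most $2$ almost everywhere, and $H^m_t|_{\partial I^2}$ is independent of $t$;
\item \textbf{(convergence)} $\sup_{m,t}\|H^m_t\|_\beta<\infty$, and on each cell the data of $H^m_t$ converge to those of $\mathbf H_t$, uniformly in $t$.
\end{itemize}
A rough surface is \emph{tree-like} if all $T_Q$ vanish and the $\bx_e$ are the increments of a map $I^2\to\G_N$ which factors continuously through an $\R$-tree.
\end{definition}

The maps $H^m$ converge uniformly, so the maps underlying a thin homotopy form a continuous homotopy relative to the boundary.

\section{Gerbe Holonomy and the Wess--Zumino Class}\label{sec:holonomy}

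In this section, we extend the holonomy of gerbes to rough surfaces. Let $O\subset V$ be open. We use Lipschitz singular chains. A \emph{differential character} on $O$ is a homomorphism $\chi$ from integer $2$-cycles to $\R/\Z$ such that, for some smooth $3$-form $F$,
\[
\chi(\partial c)=\int_cF\mod\Z\qquad\text{for all integer $3$-chains $c$}.
\]
These are the holonomies of $U(1)$-gerbes with connection, or Wess--Zumino terms \cite{Gaw}. The curvature $F$ is closed and has integer periods. Each character has a characteristic class in $H^3(O;\Z)$, and every class occurs. The characters of class zero are given by integrating smooth $2$-forms. See \cite{CS} for these facts, and \cite{HLZ} for the use of currents in this theory.

Let $\bX,\bY$ have the same boundary. Let $\Sigma$ be the sphere formed by gluing two \emph{sheets} $I^2$ along their boundaries, with the second sheet negatively oriented. We also write $\Sigma$ for its fundamental cycle. The surfaces define a map $Z:\Sigma\to V$ with image $K$, and a chain map $T$ from the cellular chains of any dyadic grid on $\Sigma$ to currents. Polynomial forms are dense among smooth forms, so
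\begin{equation}\label{eq:zero}
\Sig(\bX)=\Sig(\bY)\iff T\Sigma=0.
\end{equation}

Suppose that $K\subset O$. For a fine enough grid, there are open convex sets $Z(\sigma)\subset O_\sigma\subset O$ with $O_{\sigma'}\subset O_\sigma$ whenever $\sigma'\subset\sigma$. Both singular chains and currents are acyclic on a convex set. By the acyclic carrier theorem, there is an augmentation-preserving chain map $L$ to integer singular chains, and a map $S$ to currents with $T-L=\partial S+S\partial$, both carried by the $O_\sigma$. We define
\begin{equation}\label{eq:holonomy}
\chi(\bX,\bY)=\chi(L\Sigma)+(S\Sigma)(F)\in\R/\Z.
\end{equation}

\begin{lemma}\label{lem:holonomy}
The value \eqref{eq:holonomy} does not depend on the choices, and it has the following properties.
\begin{enumerate}
\item $\chi(\bX,\bY)+\chi(\bY,\bY')=\chi(\bX,\bY')$ if all three images lie in $O$.
\item It is continuous under convergence of the pair $(\bX,\bY)$ in any exponent.
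\item If $\chi$ is given by a $2$-form $\omega$, then $\chi(\bX,\bY)=(T\Sigma)(\omega)$ modulo $\Z$.
\item It vanishes if $\bX,\bY$ are Lipschitz surfaces with the same signature.
\end{enumerate}
\end{lemma}

\begin{proof}
We can refine grids and intersect carriers, so it suffices to compare two choices $(L,S)$ and $(L',S')$ with the same carrier. There is a carried integer homotopy $G$ with $L'-L=\partial G+G\partial$. Then $G+S'-S$ anticommutes with $\partial$, so it equals $\partial U-U\partial$ for a carried map $U$ to currents. Since $F$ is closed, $(G+S'-S)\Sigma$ vanishes on $F$. This proves independence.

For (1), use the same $L$ and $S$ on the common boundary and on both copies of each surface. For (2), keep the carrier and $L$ fixed, and construct $S$ by coning from fixed points. Then $S$ depends continuously on $T$. Part (3) follows from $F=d\omega$.

For (4), triangulate the grid and take $L=Z_\#$ and $S=0$. The cycle $L\Sigma$ is zero as a current. The homology of integral currents in $O$ is singular homology \cite{FF}, so $L\Sigma=\partial c$ for an integer singular chain $c$ in $O$. The current of $c$ is an integral cycle. By the same theorem, $\int_cF$ is a period of $F$, and so is an integer.
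\end{proof}

\begin{definition}
Suppose that $\Sig(\bX)=\Sig(\bY)$. By \eqref{eq:zero} and Lemma \ref{lem:holonomy}(3), the value $\chi(\bX,\bY)$ depends only on the characteristic class of $\chi$. It is unchanged when $O$ shrinks. The resulting homomorphism
\[
\wz(\bX,\bY):\check H^3(K;\Z)=\varinjlim_{O\supset K}H^3(O;\Z)\longrightarrow\R/\Z
\]
is the \emph{Wess--Zumino class}.
\end{definition}

We can now prove the easier parts of Theorem \ref{thm:conditions}. Stokes' theorem gives \textbf{(R)}$\Rightarrow$\textbf{(A)}. Parts (2) and (4) of Lemma \ref{lem:holonomy} give \textbf{(A)}$\Rightarrow$\textbf{(H)}. Applying \textbf{(H)} to all real multiples of a $2$-form shows that $T\Sigma=0$, and hence \textbf{(H)}$\Leftrightarrow$\textbf{(S)}. The next two sections prove \textbf{(H)}$\Rightarrow$\textbf{(R)}.

\section{Polyhedral Models and Matchings}\label{sec:matching}

In this section and the next, we assume \textbf{(H)}, so that $T\Sigma=0$. After lowering $\alpha$ slightly, we may assume that it is rational and that $\beta<\alpha<1$. Fix $N>2/\beta$. Fix a power of two $k$ such that $k^\alpha\ge2$ is an integer. We will take $k$ large in \eqref{eq:kappa}.

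The cells of \emph{level} $n$ are those of side $k^{-n}$. They span a chain complex $\cD_n$, and $\cD_n\subset\cD_{n+1}$ by subdivision. We orient the squares of each level so that their sum is $\Sigma$. Put
\[
\eps_n=k^{-\alpha n},\qquad\Lambda_n=\eps_n\Z^d\subset\Lambda_{n+1}.
\]
Constants $C$ may depend on $k$ and on the surfaces, but not on the level. We write $a\preceq b$ if $a\le C(n+1)^Cb$, where $n$ is the level under discussion.

\subsection{Formal Chains}
A \emph{formal chain} is a finite combination of oriented simplices $[x_0,\dots,x_p]$ with vertices in $V$. A simplex with a repeated vertex is zero. We fix a total order on $V$, and use it to regard formal chains as affine singular chains, and hence as currents. The \emph{size} of a chain is the sum of the absolute values of its coefficients.

A chain is \emph{near} a cell $\sigma$ of level $n$ if its vertices lie within $C\eps_n$ of $Z(z_\sigma)$. A linear map on $\cD_n$ is \emph{local} if its value on each cell is near that cell and has bounded size. A current attached to $\sigma$ is \emph{negligible} if its $\alpha$-normalized moments are $\preceq k^{-3n}$. Our aim is the following replacement for the matching of triangles in \cite{BL}.

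\begin{proposition}\label{prop:matching}
There are chain maps $\gamma_n$ from $\cD_n$ to integer formal chains, and integer formal $2$-chains $\varphi_ne$ for the edges $e$ of level $n$, with the following properties.
\begin{enumerate}
\item We have $\gamma_nv=[Z(v)]$. The chain $\gamma_ne$ is that of a polygonal path near $e$, with boundedly many segments and with truncated signature $\bx_e$.
\item The chain $\gamma_nQ$ is near $Q$ and has size $\preceq1$, and $\gamma_nQ-T_Q$ is negligible. Moreover $\gamma_n\Sigma=0$.
\item The map $\varphi_n$ is local, its values have zero moments, and $\partial\varphi_ne=\gamma_{n+1}e-\gamma_ne$.
\item For each square $Q$ of level $n$, the cycle
\[
B_Q=\gamma_{n+1}Q-\gamma_nQ-\varphi_n\partial Q
\]
is a sum of $\preceq1$ negligible integer formal cycles near $Q$, each of size $\preceq1$. These summands, taken over all $Q$ of level $n$, can be partitioned into pairs $\{b,-b\}$.
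\end{enumerate}
\end{proposition}

We call the nonzero summands in (4) the \emph{particles} of level $n$ \emph{born at} $Q$. The two members of a pair are \emph{partners}.

We will repeatedly use the following cone construction. For a cell $\sigma$ of level $n$, let $y_\sigma\in\Lambda_n$ be a point nearest to $Z(z_\sigma)$. Let $\Phi$ be a map of degree $r\ge0$ from $\cD_n$ to formal chains or to currents, with $\partial\Phi=(-1)^r\Phi\partial$. If $r=0$, assume that its values on vertices have augmentation zero. Define $\Phi^c$ by induction on the dimension of cells:
\begin{equation}\label{eq:cone}
\Phi^c\sigma=y_\sigma*\big(\Phi\sigma-(-1)^r\Phi^c\partial\sigma\big),\qquad\text{so that}\qquad\partial\Phi^c+(-1)^r\Phi^c\partial=\Phi.
\end{equation}
Here $y*$ is the cone with apex $y$. This operation preserves locality and integrality. The cone is dual to the Poincar\'e homotopy operator, which preserves $\Omega^\bullet_N$. Therefore \emph{the moments of $\Phi^c$ depend only on the moments of $\Phi$}.

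\subsection{A Model with Real Coefficients}

\begin{lemma}\label{lem:projection}
There are chain maps $\Pi_n$ from currents to real formal chains with vertices in $\Lambda_n$, which preserve moments. There are linear maps $h_n$ from currents to real formal chains with vertices in $\Lambda_{n+1}$, such that
\[
\Pi_{n+1}-\Pi_n=\partial h_n+h_n\partial
\]
and all values of $h_n$ have zero moments. Both maps enlarge supports by at most $C\eps_n$, and $\Pi_nT$ and $h_nT$ are local on $\cD_n$.
\end{lemma}

\begin{proof}
Let $\psi\in C_c^\infty(V)$ have integer translates summing to $1$. Let $l_a$ be the Lagrange basis polynomials for the grid $\{0,\dots,N\}^d$, and put $\phi(x)=\sum_a(\psi l_a)(x+a)$. For $y\in\Lambda_n$, set $\phi_y(x)=\phi((x-y)/\eps_n)$. Then $\sum_yq(y)\phi_y=q$ for every polynomial $q$ of degree at most $N$. For a $p$-current $A$, define
\[
\Pi_nA=\sum_{y_0,\dots,y_p\in\Lambda_n}A(\phi_{y_0}\,d\phi_{y_1}\wedge\dots\wedge d\phi_{y_p})\,[y_0,\dots,y_p].
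\]
This is a chain map, because $\sum\phi_y=1$ and $\sum d\phi_y=0$.

For $\omega\in\Omega^p_N$, the function $c_\omega(x_0,\dots,x_p)=\int_{[x_0,\dots,x_p]}\omega$ is a polynomial of degree at most $N$. Hence
\[
\sum c_\omega(y_0,\dots,y_p)\,\phi_{y_0}(x_0)\cdots\phi_{y_p}(x_p)=c_\omega(x_0,\dots,x_p).
\]
Differentiate once in each of $x_1,\dots,x_p$, restrict to the diagonal, and take wedge products. The lowest order term of $c_\omega(x,x+v_1,\dots,x+v_p)$ is $\omega_x(v_1,\dots,v_p)/p!$, so the right side becomes $\omega$. Thus $(\Pi_nA)(\omega)=A(\omega)$.

Next, apply the formula for $\Pi_n$ to the product partition of unity $\phi_y\phi'_{y'}$, where $\phi'_{y'}$ are the functions of level $n+1$. We obtain a chain map to ordered chains on $\Lambda_n\times\Lambda_{n+1}$ whose two projections are $\Pi_n$ and $\Pi_{n+1}$. Let $h_n$ be its composite with the prism operator $\sum_i(-1)^i[y_0,\dots,y_i,y_i',\dots,y_p']$. In the computation above, the right side is now $\sum_i(-1)^ic_\omega(x_0,\dots,x_i,x_i,\dots,x_p)=0$. So $h_nA$ has zero moments. Locality follows from Lemma \ref{lem:extension}(2).
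\end{proof}

Define an integer chain map $L_n$ by $L_nv=[y_v]$ and $L_n\sigma=y_\sigma*L_n\partial\sigma$. Then define, on $\cD_n$,
\[
S_n=(\Pi_nT-L_n)^c,\quad G_n=(L_{n+1}-L_n)^c,\quad J_n=h_nT,\quad U_n=(G_n+S_{n+1}-S_n-J_n)^c.
\]
The last bracket anticommutes with $\partial$, by \eqref{eq:cone} and Lemma \ref{lem:projection}. All these maps are local, and $G_n$ has integer coefficients. The values of $L_n$ and $S_n$ have vertices in $\Lambda_n$, and those of the other maps have vertices in $\Lambda_{n+1}$. In particular, each value on a cell involves boundedly many simplices. We have $J_n\Sigma=0$, and
\begin{equation}\label{eq:real}
\Pi_nT-L_n=\partial S_n+S_n\partial,\qquad G_n+S_{n+1}-S_n-J_n=\partial U_n-U_n\partial.
\end{equation}

\subsection{Integrality}
The next lemma is the only place where we use more than the equality of signatures.

\begin{lemma}\label{lem:integral}
The values of $S_n$ and $U_n$ on squares can be changed, keeping \eqref{eq:real}, locality and the sets of allowed vertices, so that all $S_n\Sigma$ and $U_n\Sigma$ have integer coefficients.
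\end{lemma}

\begin{proof}
Let $O_n$ be the union of the open balls of radius $C_1\eps_n$ about the points $Z(v)$, where $v$ is a vertex of level $n$. Choose $C_1$ so that $K\subset O_n$, and so that each simplex occurring in $L_j,S_j,G_j,U_j$ for $j\ge n$ lies in one of these balls.

\emph{Step 1.} Let $\chi$ be a character on $O_n$ with curvature $F$. We claim that
\begin{equation}\label{eq:vanish}
\chi(L_n\Sigma)+(S_n\Sigma)(F)=0\mod\Z.
\end{equation}
By \eqref{eq:real}, the quantity $\chi(L_j\Sigma)+(S_j\Sigma)(F)$ is independent of $j\ge n$. Let $S_j'=(T-\Pi_jT)^c$. Its values are currents with zero moments and with bounded normalizations. Taylor expansion of $F$ therefore gives $(S'_j\Sigma)(F)=O(k^{2j}\eps_j^{N+1})\to0$. For large $j$, the pair $(L_j,S_j+S_j')$, restricted to a fixed grid, is admissible in \eqref{eq:holonomy}. So \eqref{eq:vanish} follows from \textbf{(H)}.

\emph{Step 2.} Since $\partial S_n\Sigma=-L_n\Sigma$, the chain $S_n\Sigma$ is a cycle modulo $\Z$. Let $z$ be an integer $3$-cocycle on $O_n$. By de Rham's theorem, $z+\delta a=F$ for a closed form $F$ and a real cochain $a$. Then $a$ modulo $\Z$ is a character with curvature $F$, and \eqref{eq:vanish} gives
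\[
z(S_n\Sigma)=(S_n\Sigma)(F)+a(L_n\Sigma)\in\Z.
\]
The space $O_n$ has the homotopy type of a finite complex, so $H_3(O_n;\R/\Z)$ is the Pontryagin dual of $H^3(O_n;\Z)$. Thus $S_n\Sigma$ is a boundary modulo $\Z$ in $O_n$. By the theorem on small simplices, it bounds a chain each of whose simplices lies in one of the balls. Replace each simplex by its list of vertices, and round these to $\Lambda_n$. This gives a formal $4$-chain $W_n$ with coefficients in $\R/\Z$ and with $\partial W_n=S_n\Sigma$.

\emph{Step 3.} We make these choices compatible. Let $C_2=2C_1+2\sqrt d$. We seek a formal $4$-chain $W_n$ on $\Lambda_n$ and a formal $5$-chain $W_n'$ on $\Lambda_{n+1}$ for each $n$, with coefficients in $\R/\Z$, such that
\begin{equation}\label{eq:W}
\partial W_n=S_n\Sigma,\qquad W_{n+1}-W_n-U_n\Sigma=\partial W'_n\qquad\text{modulo }\Z.
\end{equation}
We also require each of their simplices to lie in a ball of radius $C_2\eps_n$ centred on $K$. Each unknown then ranges over a finite-dimensional torus. By compactness, it suffices to find $W_0,\dots,W_m$ and $W'_0,\dots,W'_{m-1}$ for each $m$.

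Take $W_m$ from Step 2 and descend. Given $W_{n+1}$, the chain $W^*=W_{n+1}-U_n\Sigma$ has boundary $S_n\Sigma$ modulo $\Z$, by \eqref{eq:real}. Its simplices lie in balls of radius $C_2\eps_n/2$ centred on $K$. Let $W_n$ be its rounding to $\Lambda_n$, and let $W_n'$ be the prism from $W_n$ to $W^*$. The prism over $\partial W^*$ vanishes, because its vertices already lie in $\Lambda_n$. So \eqref{eq:W} holds.

\emph{Step 4.} Lift the coefficients of $W_n$ and $W_n'$ to $[0,1)$, and assign each of their simplices to a square of level $n$ which it is near. Each square receives boundedly many simplices. This defines local maps $\mathcal W_n,\mathcal W_n'$, zero on vertices and edges, with $\mathcal W_n\Sigma=W_n$ and $\mathcal W'_n\Sigma=W'_n$. Replace $S_n$ by $S_n-\partial\mathcal W_n$, and $U_n$ by $U_n-\mathcal W_{n+1}+\mathcal W_n+\partial\mathcal W_n'$. This preserves \eqref{eq:real}, and \eqref{eq:W} gives integrality.
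\end{proof}

\subsection{Binary Expansions}
We now imitate real coefficients by integer chains.

\begin{lemma}\label{lem:dilates}
For every $3$-simplex $\tau$ and $s\in[0,1]$, there is an integer formal chain in the convex hull of $\tau$ with the same moments as $s\tau$. Its size is bounded in terms of $N$.
\end{lemma}

\begin{proof}
The map $(\lambda_1,\dots,\lambda_N)\mapsto(\sum_j\lambda_j^\nu)_{1\le\nu\le N}$ on $(0,1)^N$ is a local diffeomorphism where the $\lambda_j$ are distinct. So the differences of its values contain a ball about $0$. For a fixed large integer $M$, this ball contains $(s/M,\dots,s/M)$. We obtain $2MN$ numbers $\lambda_j\in(0,1)$ and signs with $\sum\pm\lambda_j^\nu=s$ for $1\le\nu\le N$. Dilation by $\lambda$ about a vertex of $\tau$ multiplies the moments of weight $\nu$, centred at that vertex, by $\lambda^\nu$. The corresponding signed sum of dilates is the required chain.
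\end{proof}

\begin{remark}
The moments of integer sums of boundaries of tetrahedra therefore form a real vector space, whose annihilator consists of the closed forms. Joining the tetrahedra to the origin by tails, we see that every truncated closed formal $2$-current is the truncated signature of a closed piecewise linear surface. This is the analogue of Chow's theorem raised in \cite[\S6]{BL}.
\end{remark}

Consider formal $3$-chains with coefficients in the polynomial ring $\Z[u]$. We define a $\Z$-linear map $\rho$ from these chains to integer formal $2$-cycles. For a simplex $\tau$ with its vertices in increasing order, let $\rho(\tau)=\partial\tau$. For $i\ge1$, let $\rho(u^i\tau)$ be the boundary of the chain in Lemma \ref{lem:dilates} with $s=2^{-i}$. Then $\rho(a)$ has the same moments as $\partial a|_{u=1/2}$.

At level $n$, define $p_n$ by $2^{p_n}=k^{3n}$. For a real number $s$, put
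\[
\langle s\rangle=\lfloor s\rfloor+\sum_{i=1}^{p_n}d_iu^i,
\]
where the $d_i$ are the binary digits of $s-\lfloor s\rfloor$. Order the squares of level $n$. For a family of real numbers $(s_Q)$, put
\begin{equation}\label{eq:round}
\tilde s_Q=\Big\langle\sum_{Q'\le Q}s_{Q'}\Big\rangle-\Big\langle\sum_{Q'<Q}s_{Q'}\Big\rangle.
\end{equation}
This polynomial vanishes if $s_Q=0$. Its coefficients are bounded by $|s_Q|+1$, and its value at $1/2$ is within $k^{-3n}$ of $s_Q$. If $\sum s_Q$ is an integer, then $\sum\tilde s_Q=\sum s_Q$ exactly.

\begin{proof}[Proof of Proposition \ref{prop:matching}]
\emph{The $1$-skeleton.} By Chow's theorem \cite[Theorem 7.28]{FV}, the compact sets $\{e^{v_1}\cdots e^{v_M}:|v_i|\le M\}$ cover $\G_N$. By Baire's theorem, one of them contains a neighbourhood of the identity. Dilating it gives the polygonal paths in (1).

On vertices and edges, $\gamma_n$ has the same moments as $T$, and so as $\Pi_nT$. On these cells, define the local integer maps
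\[
\hat S_n=(\gamma_n-L_n)^c,\qquad\varphi_n=(\gamma_{n+1}-\gamma_n)^c,\qquad\hat U_n=(G_n+\hat S_{n+1}-\hat S_n-\varphi_n)^c.
\]
They have the same moments as $S_n$, $0$ and $U_n$, respectively. Since $\varphi_n$ vanishes on vertices, (3) holds.

\emph{Squares.} Apply \eqref{eq:round} to the coefficient of each simplex in the families $(S_nQ)$ and $(U_nQ)$. This gives chains $\tilde S_nQ$ and $\tilde U_nQ$ over $\Z[u]$. By Lemma \ref{lem:integral}, we have $\tilde S_n\Sigma=S_n\Sigma$ and $\tilde U_n\Sigma=U_n\Sigma$. Define
\[
\gamma_nQ=L_nQ+\hat S_n\partial Q+\rho(\tilde S_nQ).
\]
Then $\partial\gamma_nQ=\gamma_n\partial Q$. By \eqref{eq:real}, the moments of $\gamma_nQ$ differ negligibly from those of $\Pi_nT_Q$, which are those of $T_Q$. Also $\gamma_n\Sigma=L_n\Sigma+\partial S_n\Sigma=0$. This proves (2).

\emph{A decomposition of $B_Q$.} For $y\in\Lambda_n$, consider the real formal $3$-chains which have zero moments and whose vertices lie in $\Lambda_{n+1}$ within $C\eps_n$ of $y$. Up to translation and scaling, they form a fixed finite-dimensional space defined over $\mathbb Q$. Choose a fixed basis of integer chains, and transport it to a basis $\psi_{y,i}$ at $y$. Expanding $J_nQ=\sum_yh_n(\phi_yT_Q)$ term by term gives
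\[
J_nQ=\sum_{y,i}s^{y,i}_Q\,\psi_{y,i}.
\]
The coefficients are bounded, vanish unless $y$ is near $Q$, and depend linearly on $T_Q$. In particular $\sum_Qs_Q^{y,i}=0$. Put $\tilde J_nQ=\sum\tilde s^{y,i}_Q\psi_{y,i}$.

For each edge $e$, with a fixed orientation, put $\tilde U_ne=\langle U_ne\rangle$ coefficientwise. Let
\[
E_Q=G_nQ+\tilde S_{n+1}Q-\tilde S_nQ-\tilde J_nQ-\partial\tilde U_nQ+\tilde U_n\partial Q.
\]
The definitions of $G_n$ and $\hat U_n$ give $B_Q=\rho(G_nQ+\tilde S_{n+1}Q-\tilde S_nQ)+\partial\hat U_n\partial Q$. Hence
\begin{equation}\label{eq:four}
B_Q=\rho(\tilde J_nQ)+\rho(\partial\tilde U_nQ)+(\partial\hat U_n-\rho\tilde U_n)\partial Q+\rho(E_Q).
\end{equation}

\emph{Matching.} We write each of the four terms as an integer combination of negligible cycles from a list which does not depend on $Q$. For each $Q$, only $\preceq1$ of these cycles occur. They are near $Q$, and they have size $\preceq1$ and bounded coefficients. We check that the coefficients of each nonzero cycle sum to zero over $Q$. Its positive and negative occurrences can then be paired, which proves (4).

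The first term uses the cycles $\rho(u^j\psi_{y,i})$, which have zero moments. Their coefficients sum to zero by \eqref{eq:round}.

The second term uses the cycles $\rho(u^j\partial\tau)$ for $4$-simplices $\tau$, which also have zero moments. For $j=0$ this cycle is zero. For $j\ge1$ its coefficients sum to zero, because $\tilde U_n\Sigma$ is constant in $u$.

The third term uses the cycles $\partial\hat U_ne-\rho\tilde U_ne$. They are negligible, because $\hat U_ne$ and $U_ne$ have the same moments. Each occurs in two squares, with opposite signs.

For the last term, \eqref{eq:real} gives $\sum_QE_Q=0$ and $E_Q|_{u=1/2}=O(2^{-p})$, where $p=p_{n+1}$. Let $f(u)=\sum_{i\le p}f_iu^i$ be the coefficient of a simplex $\tau$ in $E_Q$. The $f_i$ are bounded. There are unique integers $q_i$, linear in $f$, with
\[
f(u)=\sum_{i<p}q_i\,u^i(1-2u)+q_pu^p.
\]
The number $q_p=2^pf(1/2)$ is bounded. Since $q_{i-1}=(q_i-f_i)/2$, all $q_i$ are bounded. By linearity, each $q_i$ sums to zero over $Q$. Finally, the cycles $\rho(u^i(1-2u)\tau)$ have zero moments, and $\rho(u^p\tau)$ is negligible.
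\end{proof}

\section{Thin Homotopy of Rough Surfaces}\label{sec:homotopy}

In this section, we construct the Lipschitz homotopies $H^m$ of Definition \ref{def:thin}. There are three steps.
\begin{enumerate}
\item \emph{Coarsening.} On each sheet, we pass from the model of level $m$ to the model of level $0$, and store the particles which are released.
\item \emph{Sorting.} We regroup the particles by their position in $V$, until the two sheets carry the same map.
\item \emph{Estimates.} We bound the rough norms and let $m\to\infty$.
\end{enumerate}
From now on, each sheet has the standard orientation of $I^2$. Two partners are therefore opposite if they lie on the same sheet, and equal otherwise.

\subsection{Pictures}
For a finite subset of $V$, let $A$ be the $2$-skeleton of the abstract regular simplex with that vertex set and with unit edges. A \emph{picture} on a convex polygon $D$ is a Lipschitz map $D\to A$ which sends $\partial D$ to the $1$-skeleton $A^1$. Its \emph{chain} is its class in $H_2(A,A^1)$, which is an integer formal $2$-chain. We compose pictures with the simplexwise affine map $A\to V$ without change of notation.

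A picture may have finitely many labelled \emph{slots}. These are disjoint squares in the interior of $D$, on each of which the picture is constant and equal to a vertex. All squares have sides parallel to the axes. The \emph{complexity} is at most $p$ if, after $D$ is scaled to diameter $1$, the map to $A$ is $p$-Lipschitz and the slots have side at least $1/p$. Our polygons will have finitely many shapes, up to similarity. The following lemma is proved in Appendix \ref{apx:hurewicz}.

\begin{lemma}\label{lem:hurewicz}
Let $D$ have diameter $1$, and let $p\ge2$. The following hold with a constant $C$ depending only on $D$.
\begin{enumerate}
\item Suppose that we are given an integer $2$-chain $z$ in $A$ of size at most $p$, a $p$-Lipschitz loop $\partial D\to A^1$ of class $\partial z$, and a list of at most $p$ vertices. Then the loop extends to a picture of complexity at most $p^C$ with chain $z$ and with slots having the listed values.
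\item Suppose that two pictures of complexity at most $p$ have the same boundary values, chain and labelled slot values. Then they are joined by a Lipschitz homotopy in $A$, relative to $\partial D$, through pictures of complexity at most $p^C$. The slots move by Lipschitz families of translations and dilations.
\end{enumerate}
\end{lemma}

We call a homotopy as in (2) a \emph{move}. Anything placed in a slot is carried along with the slot. A picture of level $n$ will always have complexity $\preceq1$ and vertices in a ball of radius $C\eps_n$ centred on $K$. As a map to $V$, it then has Lipschitz constant $\preceq\eps_n/\operatorname{diam}D$, and this remains true during a move.

\subsection{Blocks}
We need two simple devices. A \emph{stalk} from $x$ to $x'$ is a map on a square which equals $x$ on the boundary and $x'$ on the concentric square of half the side. In between, it is an affine function of the sup-norm distance from the centre. The inner square is its \emph{top}.

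A \emph{yard} of capacity $M$ is a square divided into $\lceil\sqrt M\rceil^2$ equal boxes, with a constant background value. An object is \emph{parked} in a box if it occupies the concentric square of one third the side. The gaps form corridors. So a parked object can slide out of the yard, or into any empty box, without meeting the others.

Choose a common vertex for each pair of partners, and call it their \emph{address}. The particles born at a square $Q$ of level $n$, or at its subsquares, have addresses within $C\eps_n$ of $Z(z_Q)$. Fix $C_3>2C$. The \emph{cubes} of level $n$ are the half-open cubes of the grid $C_3\Lambda_n$. They are nested, and we write $x_P$ for the centre of a cube $P$.

A \emph{node} of level $n$ is a pair $(Q,P)$ of a square and a cube of level $n$, such that $P$ contains the address of a particle born at $Q$ or at a subsquare of $Q$. Its \emph{children} are the nodes $(Q',P')$ of level $n+1$ with $Q'\subset Q$ and $P'\subset P$. Each node of positive level has a unique parent. There are at most $2^d$ nodes with a given $Q$, so each node has at most $2^dk^2$ children.

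We represent a particle of level $n$ with address in $P$ by a picture on a square, with that particle as its chain and with constant boundary value $x_P$. We use the same picture for equal partners, and mirror images for opposite partners.

The \emph{block} of a node $(Q,P)$ is a yard of capacity $2^dk^2+1$ with background $x_P$. For each child $(Q',P')$, we park in it a stalk from $x_P$ to $x_{P'}$. The top of this stalk is a slot containing the block of the child. We also park a smaller yard. It holds a slot for each particle born at $Q$ with address in $P$, and the particle lies in that slot. In the homotopy $H^m$, \emph{all blocks of level $m$ are replaced by constants}, so that the recursion is finite. Every other choice is made once, independently of $m$.

The side of a child block is at least $c/k$ times that of its parent, where $c\in(0,1)$ depends only on $d$. We will decrease $c$ once more in \eqref{eq:yards}, again depending only on $d$. Put $r_n=(c/k)^n$, and take $k$ so large that $k^{-\alpha}<(c/k)^\beta$. Then there is $\kappa\in(1/k,1)$ such that, for every $C$,
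\begin{equation}\label{eq:kappa}
(n+1)^C\eps_n=O(\kappa^nr_n^\beta).
\end{equation}

\subsection{Coarsening}
To keep the boundary fixed, we leave a frame behind at each level. Let $I_n\subset I^2$ be the square of points at distance at least $k^{-n}/4$ from $\partial I^2$. The grid lines of level $n$ and the diagonals at the four corners divide $I_{n+1}\setminus I_n$ into convex quadrilaterals. There is one such \emph{frame} $D_e$ for each boundary edge $e$ of level $n$. We orient these edges counterclockwise.

For $0\le n\le m$, \emph{state} $n$ of a sheet is the following map.
\begin{itemize}
\item On $Q\cap I_n$, for $Q$ of level $n$, it is a picture with chain $\gamma_nQ$. Its sides trace the polygonal paths $\gamma_ne$, spending equal time on each segment. It has a slot for each node $(Q,P)$, containing the block of that node.
\item On a frame $D_e$ of level $j$, where $n\le j<m$, it is a picture with chain $\varphi_je$. It traces $\gamma_je$ on the inner side, as in state $j$, and $\gamma_{j+1}e$ on the outer side, as in state $j+1$. It is constant on the other two sides.
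\item Outside $I_m$, it factors through the nearest point retraction onto $I_m$.
\end{itemize}
These pictures exist by Proposition \ref{prop:matching} and Lemma \ref{lem:hurewicz}(1). We use the same frames on both sheets.

We pass from state $n+1$ to state $n$ by moves, performed one at a time. First take each interior edge $e$ of level $n$, with adjacent squares $Q$ and $Q'$. Replace the pictures on $Q\cap I_{n+1}$ and $Q'\cap I_{n+1}$ by new ones with the same lists of slots. The new common side traces $\gamma_ne$ on $e\cap I_n$ and is constant on the remaining parts. The two chains are changed by $-\varphi_ne$ and $+\varphi_ne$, according to the sign of $e$ in their boundaries. The total chain on the union is unchanged, so a move achieves this replacement.

After this, the chain on $Q\cap I_{n+1}$ is $\gamma_{n+1}Q$ minus $\varphi_n$ of the interior part of $\partial Q$. By Proposition \ref{prop:matching}(4), it is the sum of $\gamma_nQ$, the chains of the frames of level $n$ in $Q$, and the particles born at $Q$. This is also the chain of state $n$ on $Q\cap I_{n+1}$, regarded as a picture whose slots hold the blocks of level $n+1$. So one further move for each $Q$ leads to state $n$.

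\subsection{Sorting}
For a cube $P$, let $M_P$ be the number of nodes $(Q,P)$ on both sheets together. We consider only cubes with $M_P>0$. We say that the two sheets are \emph{sorted to level} $n$ if there are disjoint squares $R_P$, indexed by the cubes of level $n$, with the following properties.
\begin{itemize}
\item The maps on the two sheets agree outside the $R_P$.
\item On each sheet, $R_P$ is a yard of capacity $M_P$ with background $x_P$. The objects parked in it are the blocks of the nodes $(Q,P)$ of that sheet.
\end{itemize}
Since $\gamma_0\Sigma=0$, the two sheets have the same chain at level $0$. We may therefore use the same picture for both in state $0$, with a square $R_P$ of value $x_P$ for each cube of level $0$, and park the blocks there. The sheets are then sorted to level $0$.

Suppose that they are sorted to level $n<m$. We treat the yards $R_P$ one at a time, using a square inside each of the four quarters of $R_P$. Shrink the old yard into the first square. The second square is a yard, called the \emph{store}, for the $\preceq M_P$ particles of level $n$ with address in $P$. The fourth square is left free.

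In the third square, grow a stalk from $x_P$ to $x_{P'}$ for each cube $P'\subset P$ of level $n+1$. Its top contains the new yard $R_{P'}$, and beside it a free square of the same size, called the \emph{gate}. To choose the sizes, let $\nu$ be the number of these cubes, and put
\[
a_{P'}=\frac12\Big(\frac{M_{P'}}{\sum_{P''\subset P}M_{P''}}+\frac1\nu\Big).
\]
Squares whose sides are powers of $1/2$ and whose total area is at most $1$ can be packed in the unit square, largest first. So we can give $R_{P'}$ at least an absolute constant times $a_{P'}$ of the area of $R_P$. Since $\sum M_{P'}\le2^dk^2M_P$, we obtain
\begin{equation}\label{eq:yards}
\frac{\operatorname{side}R_{P'}}{\sqrt{M_{P'}}}\ge\frac ck\cdot\frac{\operatorname{side}R_P}{\sqrt{M_P}}
\end{equation}
with $c$ depending only on $d$. Thus blocks parked in yards of level $n$ have side at least a constant times $r_n$. We use the same layout on both sheets.

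Now take the blocks in the old yard one at a time. Slide the block to the fourth square and enlarge it to fill that square. Slide the slots of its particles to the store. Next, regard $R_P$ as a picture whose slots are the old yard, the store, the new yards, and the blocks of the children of the present node. This picture consists of stalks, so its chain is zero. Its complexity is bounded, because $\nu\le k^{\alpha d}$. One move removes the stalks of the present block and parks each child in the appropriate gate. From there, slide the children to their new yards. Objects are rescaled as needed to pass through the corridors.

When the old yard is empty, bring any two partners in the same store side by side as mirror images, and fold them away. Explicitly, the map $g(|z_1|,z_2)$ on a doubled square is contracted through the maps $g(\max(|z_1|,t),z_2)$. Each remaining particle has an equal partner on the other sheet, and we put the two in the same position. When all $P$ have been treated, the sheets are sorted to level $n+1$.

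Blocks of level $m$ are constant, so sheets sorted to level $m$ carry the same map. Let $H^m$ consist of coarsening and sorting on the first sheet, followed by the reverse of these operations on the second. We use a timetable independent of $m$. On the first sheet, the passage from state $n+1$ to state $n$ occupies $[2^{-n-3},2^{-n-2}]$. Sorting from level $n$ to level $n+1$ occupies $[\frac12-2^{-n-2},\frac12-2^{-n-3}]$. The second sheet uses the reflected intervals, and $H^m$ is stationary at all other times.

One refinement is needed. A particle does not fill its slot. It occupies a \emph{dyadic} square of comparable side inside the slot, and we then call it \emph{aligned}. It is born aligned. As its slot moves, it stays at rest, except for short hops from one such dyadic square to the next. A slot of level $n$ moves during only finitely many stages, so finitely many hops suffice. We choose the hops of the particles of any one level to occur in disjoint time intervals. Equal partners end in the same dyadic square. Thus, at any time, all particles of a given level which have been born are aligned, except for at most one which is hopping and one pair which is being folded.

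Each $H^m$ is Lipschitz and fixes the boundary. Its image lies in finitely many triangles, so its rank is at most $2$.

\subsection{Estimates}
A \emph{round of insertions} replaces a map on finitely many nonoverlapping squares, on each of which it is constant, by Lipschitz \emph{pieces} with the same boundary values.

\begin{lemma}\label{lem:insertion}
Let $f_0$ be a Lipschitz surface, and let $f_{j+1}$ be obtained from $f_j$ by boundedly many rounds of insertions. Suppose that at step $j$:
\begin{enumerate}
\item a piece on a square of side $s$ has Lipschitz constant at most $C\kappa^js^{\beta-1}$;
\item all but boundedly many pieces are stalks, or distinct aligned particles of level $j$ on squares of side $\succeq r_j$.
\end{enumerate}
Then, on every edge and square, the $\beta$-normalized data of $f_j$ and $f_{j+1}$ differ by $O(\kappa^j)$. In particular, $\|f_j\|_\beta$ is bounded. The constants depend on $f_0$ only through $\|f_0\|_\beta$. If all pieces are stalks, this holds for any $\beta,\kappa\in(0,1)$.
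\end{lemma}

\begin{proof}
Each round changes the $\beta$-H\"older seminorm by $O(\kappa^j)$, so these seminorms are bounded. Fix a cell $\sigma$ of side $\ell$, and rescale $V$ by $\ell^{-\beta}$. Since $s^{\beta-1}\min(s,\ell)\le\ell^\beta$, a piece restricted to $\sigma$ has length $O(\kappa^j)$ if $\sigma$ is an edge, and area $O(\kappa^{2j})$ if $\sigma$ is a square. This settles the case in which $\sigma$ lies inside one piece. In the remaining case, the value at $z_\sigma$ changes by $O(\kappa^j)$. Moreover, an aligned particle whose interior meets $\sigma$ is then contained in $\sigma$.

Let $\sigma$ be a square. Currents add under insertion. Stalks contribute zero, and the exceptional pieces contribute $O(\kappa^j)$ to the moments. If $\sigma$ contains an aligned particle, then $\eps_j\le C\ell^\beta$ by \eqref{eq:kappa}. So this particle contributes $\preceq k^{-3j}$. There are $\preceq k^{2j}$ particles of level $j$, and their total contribution is $\preceq k^{-j}$. The bounds on the moments now follow by induction on the weight, since a change of centre involves only moments of lower weight.

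Let $\sigma$ be an edge. Write $\bs(z)$ and $\bs'(z)$ for the signatures of its initial segment ending at $z$, before and after a round. By Chen's identity,
\[
\bs'(z)=\Big(\prod_i\bs(z_i)\,b_i\,\bs(z_i)^{-1}\Big)\bs(z).
\]
Here $b_i$ is the signature of the $i$th piece along this segment, and $z_i$ is the first point of the segment in that piece. A stalk which is crossed completely traces a closed path in a line, so it has $b_i=1$. Aligned particles do not contribute. Hence only boundedly many $b_i$ differ from $1$, and they differ by $O(\kappa^j)$. It follows that the part of $\bs'-\bs$ in a given tensor degree is bounded by $\kappa^j$ times a polynomial in the suprema of the lower degree parts of $\bs$. For $f_0$, all these suprema are bounded by Lemma \ref{lem:extension}(1). Induction on the degree completes the proof.
\end{proof}

The \emph{body} of $H^m_t$ is obtained by deleting the blocks. More precisely, during coarsening it consists of the current pictures and frames with empty slots, and a picture undergoing a move is counted in full. During sorting, it is state $0$ with empty yards.

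The map $H^m_t$ is obtained from its body by insertions of levels $j<m$. The pieces of level $j$ are stalks, aligned particles, and at most three others: a hopping particle, a folding pair, and a picture undergoing a sorting move. Two rounds per level suffice. Each piece occupies a square of side $s\succeq r_j$ and has Lipschitz constant $\preceq\eps_j/s$. Indeed, the sizes in the states and the sorted configurations are controlled by the definition of blocks and by \eqref{eq:yards}. The additional shrinking during a move or a slide is temporary, and does not accumulate. By \eqref{eq:kappa}, Lemma \ref{lem:insertion} applies uniformly in $m$ and $t$.

\begin{lemma}\label{lem:body}
The norm $\|\cdot\|_\beta$ of the body is bounded uniformly in $m$ and $t$. In state $n$ of the first sheet, and during the passage to it, the $\beta$-normalized data of the body on cells of side at least $k^{-n}$ differ from those of $\bX$ by $O(\kappa^n)$. The same holds for the second sheet and $\bY$.
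\end{lemma}

\begin{proof}
Let $\sigma$ have side $\ell\ge k^{-n}$. The body agrees with $X$ at the vertices of level $n$. All edges of level $n$, except possibly the one being moved, have signature $\bx_e$. The exceptional edge has length $\preceq\eps_n$. The chains $\varphi_je$ have zero moments. So all squares $Q$ of level $n$, except at most two, have the moments of $T_Q$ up to a negligible error. On the exceptional squares, the part being moved has area $\preceq\eps_n^2$. There are at most $k^{2n}$ squares in $\sigma$, and $\ell\ge r_n$. So \eqref{eq:kappa} gives the stated estimate, and with it a bound on the data.

Now let $\ell<k^{-n}$, and let $j$ be least with $k^{-j}\le\ell$. If $m>j$, we may replace $m$ by $j$ without changing the data of the body on $\sigma$. Indeed, the deleted frames have zero moments, and each lies in a square of level $j$. They do not change the signatures of boundary edges of level $j$, or the paths along the other edges of that level. After this replacement, the body has Lipschitz constant at most
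\[
\max_{i\le j}C(i+1)^C\eps_ik^i\le Ck^{j(1-\beta)}\le C\ell^{\beta-1}.
\]
This bounds its normalized data on $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conditions}]
It remains to finish \textbf{(H)}$\Rightarrow$\textbf{(R)}. Lemmas \ref{lem:insertion} and \ref{lem:body} bound $\|H^m_t\|_\beta$. Fix an edge or square $\sigma$, and let $m$ be so large that its side is at least $k^{-m}$. We compare $H^m_t$ and $H^{m+1}_t$ on the first sheet.

Until $H^{m+1}$ reaches state $m$, the data of both maps on $\sigma$ are within $O(\kappa^m)$ of those of $\bX$, by the two lemmas. After that time, the maps differ by the change outside $I_m$, which does not affect the data on $\sigma$, and by the insertions of level $m$. So their data again differ by $O(\kappa^m)$. The second sheet is treated in the same way. Also, $H^m$ and $H^{m+1}$ differ pointwise by $O(\eps_m)$. Thus the data converge uniformly in $t$, and the limit is a thin homotopy from $\bX$ to $\bY$.

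Finally, wherever $H^{m+1}\ne H^m$, both values lie within $C\eps_m$ of $K$. So each value of the limit either lies in $K$ or is a value of some $H^m$. This proves the statement about the image.
\end{proof}

Taking $\bY=\bX$ shows in particular that every rough surface is a limit of Lipschitz surfaces in each smaller exponent.

\section{The Kernel of the Surface Signature}

In this section, we prove Theorem \ref{thm:main} by deciding when the Wess--Zumino class survives. We use two standard facts about compact metric spaces \cite{HW}. First, if the Hausdorff measure $\mathcal H^{n+1}(K')$ is zero, then the covering dimension of $K'$ is at most $n$. Second, if $\dim K'\le n$, then $\check H^{n+1}(K';\Z)=0$, and $\check H^n(K';\Z)\to\check H^n(K;\Z)$ is onto for every closed $K\subset K'$. The image of a surface of exponent $\alpha$ has upper box dimension at most $2/\alpha$.

\subsection{Exponents Above One Half}

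\begin{proposition}\label{prop:above}
Let $\bX,\bY\in\cR_\theta$ have the same boundary. If $\theta\ge1/2$, then $\bX\sim_\theta\bY$ if and only if $\Sig(\bX)=\Sig(\bY)$ and $\wz(\bX,\bY)=0$. If $\theta\ge2/3$ or $d\le3$, then $\bX\sim_\theta\bY$ if and only if $\Sig(\bX)=\Sig(\bY)$.
\end{proposition}

\begin{proof}
Let $\theta\ge1/2$, and let $\bX=\bX^0,\dots,\bX^l=\bY$ be a chain in which consecutive surfaces are joined by thin homotopies of exponent greater than $\theta$. By Theorem \ref{thm:conditions}, all the signatures agree. Let $K'$ be the union of the images of the $\bX^i$. By \textbf{(H)} and Lemma \ref{lem:holonomy}(1), we have $\chi(\bX,\bY)=0$ for every character defined near $K'$. Since $\mathcal H^4(K')=0$, the map $\check H^3(K';\Z)\to\check H^3(K;\Z)$ is onto. Hence $\wz(\bX,\bY)=0$. The converse is Theorem \ref{thm:conditions}.

If $\theta\ge2/3$, then $\dim K\le2$. If $d\le3$, then open subsets of $V$ have no third cohomology. In both cases $\check H^3(K;\Z)=0$, and Theorem \ref{thm:conditions} applies.
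\end{proof}

\subsection{A Surface of Fractional Degree}
Let $d\ge4$, and let $\Gamma\subset\R^4\subset V$ be the oriented boundary of $[0,1]^4$.

\begin{proposition}\label{prop:example}
Let $1/2<\alpha<2/3$. There are rough surfaces $\bX_s$ of exponent $\alpha$, for $s\in\R$, with boundary $0$ and trivial signature, such that $\wz(\bX_s,\bX_{s'})\ne0$ whenever $s-s'\notin\Z$.
\end{proposition}

\begin{proof}
Choose a perfect square $q$ so large that $q^{-1}<(2q^{3/2})^{-\alpha}$. Start with the constant map $0$, and insert eight stalks of equal side, leading to the centres of the facets of $\Gamma$. Suppose that a top has been assigned to a $3$-cube. Divide the cube into $q^3$ equal cubes and the top into $q^3$ equal squares. In these squares, insert stalks to the centres of the smaller cubes, and repeat.

At depth $j$, the stalks have length $O(q^{-j})$ and side comparable to $(2q^{3/2})^{-j}$. By Lemma \ref{lem:insertion}, the process converges to a rough surface $\bX_0$ of exponent $\alpha$, whose currents on squares all vanish. Let $X$ be its underlying map. Its image lies in the union of $\Gamma$ and eight segments.

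Let $\mu$ be the measure on the limiting Cantor set which gives mass $q^{-3j}$ to each top of depth $j$. The map $X$ sends $\mu$ to the volume measure of $\Gamma$, facet by facet. A square $Q$ of side $\ell$ meets boundedly many tops of comparable side, so $\mu(Q)\le C\ell^{3\alpha}$. Since $3\alpha>1$, lines have measure zero. Let $\xi(z)$ be the unit orienting $3$-vector of the facet assigned to $z$. Then
\[
A_Q(\eta)=\int_Q\eta_{X(z)}(\xi(z))\,d\mu(z)
\]
defines an additive family of $3$-currents, with $A_Q$ supported in $X(Q)$ and $A_{I^2}=[\Gamma]$.

Let $\bX_s$ have the same map and edge data as $\bX_0$, and put $T_Q=s\,\partial A_Q$. Conditions (1) and (2) of Definition \ref{def:rough} hold because $A$ is additive and $\partial^2=0$. Condition (3) holds because the $\alpha$-normalized $A_Q$ have bounded mass. By the uniqueness argument in Lemma \ref{lem:extension}, the formula for $T_Q$ is valid on all smooth forms. The signature is trivial, since $T_{I^2}=s\,\partial[\Gamma]=0$.

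Choose $y\in(0,1)^4$ outside the image of $X$, and let $O=(\R^4\setminus\{y\})\times\R^{d-4}$. Let $F$ be the solid angle form about $y$, normalized so that $\int_\Gamma F=1$. Since $H_2(O;\Z)=0$, the rule $\chi(\partial c)=\int_cF$ defines a character. In \eqref{eq:holonomy}, we may use the same $L$ on both sheets. For $S$ we use a common choice for $\bX_0$, to which we add $sA$ on the first sheet and $s'A$ on the second. This gives $\chi(\bX_s,\bX_{s'})=s-s'$ modulo $\Z$.
\end{proof}

\subsection{Exponents Below One Half}
A surface of exponent below $1/2$ can cover a four-dimensional set. This allows us to kill the Wess--Zumino class by enlarging the image.

\begin{lemma}\label{lem:enlarge}
Let $K\subset V$ be compact, with upper box dimension at most $D$, where $D\ge4$. Let $\beta<2/D$ and $x\in V$.
\begin{enumerate}
\item There is a compact set $K'\supset K$ of upper box dimension at most $D$, with $\check H^3(K';\Z)=0$.
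\item There is a rough surface with constant boundary $x$ whose image contains $K'$, and which is a limit in exponent $\beta$ of Lipschitz surfaces of rank at most $1$ with the same boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $K_0$ be a cube containing $K$. Given $K_j$, consider the $(j+1)$st dyadic subdivision of $K_0$. Let $K_{j+1}$ be the union of the $4$-skeleton of $K_j$ in this subdivision and the closed $d$-cubes of this subdivision which meet $K$. Then $K_{j+1}\subset K_j$, and the two complexes have the same $4$-skeleton. So $H^3(K_j;\Z)=0$ for all $j$. By continuity of \v Cech cohomology, $K'=\bigcap K_j$ has $\check H^3(K';\Z)=0$. For any $D'>D$, the set $K_j$ is covered by $O(\sum_{i\le j}2^{D'i}2^{4(j-i)})=O(2^{D'j})$ cubes of the $j$th subdivision.

(2) Fix $D<D'<2/\beta$. Choose a large integer $q$ and $r>0$ such that $q^{-1}<r^\beta$ and $16q^{D'}r^2<1$. Consider the tree of $q$-adic subcubes $P$ of $K_0$ which meet $K'$, and write $|P|$ for the depth of $P$. There are $O(q^{D'j})$ cubes of depth $j$, so the weights
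\[
a(P)=\sum_{P'\subseteq P}16^{|P'|-|P|}\,r^{2|P'|}
\]
are finite. We have $a(P)\ge r^{2|P|}$, and $a(P)\ge16\sum a(P')$, where the sum is over the children of $P$.

Start with a stalk from $x$ to the centre of $K_0$. In the top assigned to $P$, pack stalks to the centres of its children, as in the proof of \eqref{eq:yards}. Each new top can be given at least the fraction $a(P')/(16\sum a(P''))$ of the area. By induction, the top assigned to $P$ has area at least a constant times $a(P)$, and so side at least a constant times $r^{|P|}$. Lemma \ref{lem:insertion} gives convergence. Each point of $K'$ lies in a nested sequence of cubes, and is the value of the limit on the intersection of their tops.
\end{proof}

\begin{proposition}\label{prop:below}
Let $\theta<1/2$, and let $\bX,\bY\in\cR_\theta$ have the same boundary and signature. Then there is a surface $\bX'\in\cR_\theta$ joined to each of them by a thin homotopy of exponent greater than $\theta$.
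\end{proposition}

\begin{proof}
We may assume that $\bX$ and $\bY$ have exponent $\alpha\in(\theta,1/2)$. Choose $\theta<\beta'<\beta<\alpha$. Apply the construction of Section \ref{sec:homotopy} to the pair $(\bX,\bX)$, with an extra empty square of constant value in state $0$. At the end of coarsening, we obtain a surface $\bX^1$ of exponent $\beta$ with the same boundary and signature as $\bX$, which is constant on some dyadic square.

Apply Lemma \ref{lem:enlarge} to the union of the images of $\bX,\bY,\bX^1$, with $D=2/\beta$ and exponent $\beta'$. Insert the resulting surface in the constant square of $\bX^1$, and call the result $\bX'$. Its image contains $K'$.

Let $\chi$ be a character defined near the image of $\bX'$. In \eqref{eq:holonomy} for the pair $(\bX',\bX^1)$, everything outside the chosen square cancels. So $\chi(\bX',\bX^1)=0$, by parts (2) and (4) of Lemma \ref{lem:holonomy}. The class of $\chi$ restricts to zero on $K'$, and hence on the images of $\bX,\bY,\bX^1$ together. Since their signatures agree, $\chi(\bX^1,\bX)=\chi(\bX^1,\bY)=0$. Thus both $(\bX',\bX)$ and $(\bX',\bY)$ satisfy \textbf{(H)}, and Theorem \ref{thm:conditions} applies.
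\end{proof}

\begin{remark}
Below exponent $1/2$, the surfaces $\bX_0$ and $\bX_{1/2}$ are joined by a chain of two thin homotopies, but not by a single one. So it is necessary to pass to the generated equivalence relation. Compare the failure of transitivity of the tree-like relation on continuous paths \cite{BCFK}.
\end{remark}

\subsection{Tree-Like Surfaces}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (2) follows from Propositions \ref{prop:above} and \ref{prop:example}, with $\theta<\alpha<2/3$. The first assertion of (1) follows from Propositions \ref{prop:above} and \ref{prop:below}.

For the last assertion, we use \cite[Theorem 1.1]{BGLY}. It states that a weakly geometric rough path $\bx:[0,1]\to\G_N$ has trivial signature if and only if $\bx=\psi\circ\phi$, where $\phi$ is a loop in an $\R$-tree and $\psi$ is continuous. In particular, tree-like surfaces have trivial signature. Conversely, suppose that $\Sig(\bX)$ is trivial, and factor its boundary loop in this way. It suffices to find a tree-like surface with the same boundary and exponent.

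Let $\pi_t$ be the retraction of the tree onto the subtree $\phi([0,t])$, and put $h(s,t)=\psi(\pi_t\phi(s))$. If $\pi_t\phi(s)\ne\pi_t\phi(s')$, then both points lie on the arc from $\phi(s)$ to $\phi(s')$. So they lie in $\phi([s,s'])$. If $t<t'$ and $\pi_tx\ne\pi_{t'}x$, then $\pi_{t'}x\in\phi([t,t'])$, and $\pi_tx$ lies on the arc from that point to $\phi(t)$. So both points lie in $\phi([t,t'])$. Hence $h$ is $\alpha$-H\"older for the homogeneous metric on $\G_N$ whenever $\bx$ is.

We have $h(s,1)=\bx(s)$, and $h$ is constant on the other three sides. Place $h$ on a collar of $\partial I^2$ and extend it by this constant. Its increments, together with $T_Q=0$, form the required surface.
\end{proof}

\subsection{Equivalent Conditions for H\"older Surfaces}
Above exponent $2/3$, the result can be stated without reference to rough topologies.

\begin{theorem}\label{thm:young}
Let $X,Y:I^2\to V$ be $\alpha$-H\"older with $\alpha>2/3$, and suppose that they agree on $\partial I^2$. The following are equivalent.
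\begin{enumerate}
\item \textbf{Signature Condition.} We have $\Sig(X)=\Sig(Y)$.
\item \textbf{Image Condition.} There is a continuous homotopy $H$ from $X$ to $Y$, relative to the boundary, with $\mathcal H^3(\im H)=0$.
\item \textbf{Factorization Condition.} The map $Z$ factors continuously as $\Sigma\xrightarrow{f}C\to V$, where $C$ is a compact metric space of covering dimension at most $2$, and $f^*=0$ on $\check H^2(C;\Z)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $\mathcal H^3(K)=0$, the Wess--Zumino class vanishes, and Theorem \ref{thm:conditions} gives (1)$\Rightarrow$(2). For (2)$\Rightarrow$(3), take $C=\im H$, in which $Z$ is null-homotopic.

Assume (3). The map $\check H^2(C;\Z)\to\check H^2(f(\Sigma);\Z)$ is onto, so $Z^*$ vanishes on $\check H^2(K;\Z)$. Let $\pi:V\to\R^3$ be linear. Then $\pi Z$ has winding number zero about every point outside the null set $\pi(K)$.

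We conclude with a degree argument as in \cite{Z3}. Let $Z_n$ be the piecewise linear interpolant of $Z$ on the grid of side $2^{-n}$, and let $w_n$ be the winding number function of $\pi Z_n$. The linear homotopy from $Z_n$ to $Z_{n+1}$ has volume $O(4^n2^{-3\alpha n})$, so $(w_n)$ is Cauchy in $L^1$. It converges to zero almost everywhere, and hence in $L^1$. By continuity of Young integration, the interpolants converge in exponent $\alpha$. Therefore
\[
(T\Sigma)(\pi^*\omega)=\lim_{n\to\infty}\int_{\R^3}w_n\,d\omega=0
\]
for every smooth $2$-form $\omega$ on $\R^3$. Polynomial $2$-forms on $V$ are spanned by the forms $\lambda^a\,dx_i\wedge dx_j$ with $\lambda$ linear, and each of these is such a pullback. So (1) holds.
\end{proof}

\appendix
\section{A Quantitative Hurewicz Lemma}\label{apx:hurewicz}

In this appendix, we prove Lemma \ref{lem:hurewicz}. Fix a vertex $o$ of $A$. Its closed star $A_o$ contains $A^1$ and contracts linearly to $o$.

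\begin{proof}[Proof of (1)]
On a collar of $\partial D$, use the linear contraction of the given loop to $o$. A $2$-chain in $A_o$ is determined by its boundary, so this part has chain $o*\partial z$. Inside the collar, use the constant $o$, except on at most $2p$ small disjoint squares. For each triangle $\tau$ of $z$, counted with sign and multiplicity, let one square parametrize the sphere $\partial(o*\tau)$. This square is left constant if $o\in\tau$. For each listed vertex, let one square carry a stalk to that vertex, with its top as the slot. The total chain is $o*\partial z+\partial(o*z)=z$, and the complexity is polynomial in $p$.
\end{proof}

\begin{proof}[Proof of (2)]
We first allow the values on $\partial D$ and on the slots to change, and restore them at the end.

Triangulate $D$ by $O(p^2)$ triangles of bounded shape and of diameter a small multiple of $1/p$. For each picture, send each vertex of the triangulation to the vertex of $A$ at which its image has the largest barycentric coordinate. Break ties by the order on $V$. This coordinate is at least $1/3$, so it stays positive on the star of the vertex. We obtain a simplicial approximation, joined to the picture by the linear homotopy. This homotopy keeps $\partial D$ in $A^1$, so it preserves the chain. It is stationary on the central halves of the slots, and we shrink the slots to these.

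Extend the linear contraction of $A_o$ to a homotopy $\Theta_t:A\to A$ starting at the identity. On a triangle $\tau\not\ni o$, do this by a fixed Lipschitz retraction of $\tau\times[0,1]$ onto $(\tau\times0)\cup(\partial\tau\times[0,1])$. The Lipschitz constant of $\Theta$ is absolute. Compose both simplicial maps with $\Theta_t$.

Each map is now equal to $o$, except on $O(p^2)$ triangles. Each of these carries an affine reparametrization of a sphere $\Theta_1|_\tau$ with $\tau\not\ni o$. The signed number of copies of $\Theta_1|_\tau$ is the coefficient of $\tau$ in the chain, so it is the same for the two pictures.

Shrink these triangles and the slots about their centres to size $p^{-C}$, much smaller than their mutual distances. They can then be moved one at a time through the constant background. The triangles can also be deformed by orientation-preserving affine maps. Two copies of $\Theta_1|_\tau$ with opposite signs can thus be placed as mirror images and folded away. After all such cancellations, the two maps contain the same spheres and the same labelled slots, and we move them to the same positions. All spatial Lipschitz constants are polynomial in $p$.

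We have obtained a free homotopy from the first picture to the second. On $\partial D$ it follows a certain homotopy of loops, waits, and then follows the same homotopy backwards. This is because the first two operations depend there only on the common boundary values. The value on each slot behaves in the same way, along the edge joining its vertex to $o$. At each time, shrink the map into the interior of $D$, and fill the resulting collar with the portion of the boundary homotopy which leads back to the original loop. Likewise, insert in each slot a stalk leading back to its original value, and take its top as the new slot. At the two ends, these collars and stalks are degenerate, and rescaling removes them. This gives the required homotopy.
\end{proof}

\end{document}
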